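\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fN}{\mathfrak N}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\End}{End}
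\DeclareMathOperator{\Vir}{Vir}

\title{The Drinfeld center of a defect between conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Drinfeld center of the category of sectors of an irreducible defect between conformal nets $\cA$ and $\cB$ is the representation category of $\bar\cA\otimes\cB$, with no finiteness condition on the nets or on the defect. We also prove that the representation category of every conformal net is factorizable, and that it is the Drinfeld center of the category of solitons. These two statements were known for nets of finite index; they now cover, for instance, the Virasoro nets with $c>1$. Along the way, we show that each of these categories of sectors is its own bicommutant.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A factor $N$ has many bimodules, but the Drinfeld center of its category of bimodules is just the category of Hilbert spaces. The reason is that the coarse bimodule $L^2N\otimes L^2N$ absorbs all the others, so a half-braiding is determined by its value on that single object.

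A fusion category has a more interesting center, and if the fusion category $\mathcal M$ is modular, then it is \emph{factorizable}: its center is $\mathcal M^{\mathrm{rev}}\boxtimes\mathcal M$~\cite{Mug}. This is an instance of boundary--bulk duality, the principle that the center of the category of excitations on a domain wall consists of the excitations on the two sides of the wall~\cite{KK,FSV,KWZ}.

For conformal nets, the domain walls are the defects of Bartels, Douglas, and Henriques~\cite{BDH3}, and the excitations are their sectors. Two cases of the duality are known, both for nets of finite index. The representation category of such a net is modular, by Kawahigashi, Longo, and M\"uger~\cite{KLM}, and hence factorizable. It is also the center of the category of solitons, by Henriques~\cite{Hen1,Hen2}. Nets of infinite index behave quite differently. The Virasoro nets with $c>1$, for example, have a continuum of irreducible representations, have irreducible representations without duals~\cite{Car}, and are not strongly additive~\cite{BSM}. The braided category of representations of such a net is the subject of recent work of Mar\'in-Salvador~\cite{MS1,MS2}, but as far as we know, boundary--bulk duality has remained open beyond finite index. In this paper we establish it for all nets and all irreducible defects.

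\subsection*{Centers and commutants}

Let $\cK\to\cE$ be a dagger tensor functor. The \emph{commutant} $\cK'$ is the category of objects of $\cE$ equipped with a unitary half-braiding with the objects of $\cK$. When the functor is the identity, the commutant is the (unitary) \emph{Drinfeld center} $Z(\cK)$. When $\cE$ is the category of bimodules over a factor, we say that $\cK$ \emph{is its own bicommutant} if the canonical functor $\cK\to\cK''$ is an equivalence. If moreover $\cK$ carries a conjugation compatible with that of bimodules, then it is a \emph{bicommutant category} in the sense of~\cite{Hen1,HP}.

\subsection*{Boundaries}

Two notions of conformal net are in use. The \emph{coordinate-free} nets of~\cite{BDH1} are strongly additive but need not have positive energy; we always take them to be irreducible. The \emph{chiral} nets, that is, the usual diffeomorphism covariant nets on the circle, have positive energy but need not be strongly additive. Our arguments need neither property, and we treat both notions at once.

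We write $\bar\cA$ for the mirror image of a net $\cA$. Folding the line at its midpoint turns an $\cA$-$\cB$-defect into a \emph{boundary} of the net $\bar\cA\otimes\cB$. This is an increasing family of factors, each obtained from the previous ones by adjoining local algebras of the net (Definition~\ref{def:boundary}). We prove our results for arbitrary boundaries.

\subsection*{Statement of results}

Let $\Sect(D)$ denote the tensor category of $D$-$D$-sectors of a defect $D$.

\begin{introthm}[Boundary--bulk duality]\label{A}
Let $\cA$ and $\cB$ be coordinate-free conformal nets, not both trivial, and let $D$ be an irreducible $\cA$-$\cB$-defect. There is a braided equivalence
\[
\Rep(\bar\cA\otimes\cB)\;\simeq\; Z(\Sect(D)).
\]
\end{introthm}

\noindent
Neither the nets nor the defect are required to be finite. The result for general boundaries is Theorem~\ref{thm:center}, and the case of defects is Corollary~\ref{cor:defect}.

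Given a subnet $\cB\subset\cA$ containing the Virasoro subnet, let $\Top(\cA|\cB)$ be the category of topological lines of $\cA$ that commute with $\cB$ (Section~\ref{sec:inclusions}).

\begin{introthm}[Centers of representations, solitons, and topological lines]\label{B}
Let $\cA$ be any non-trivial chiral conformal net.
\begin{enumerate}[\rm(i)]
\item The category $\Rep(\cA)$ is factorizable: $Z(\Rep(\cA))\simeq\Rep(\bar\cA\otimes\cA)$.
\item The Drinfeld center of the category of solitons of $\cA$ is $\Rep(\cA)$.
\item For a subnet $\cB\subset\cA$ as above, of any index, $Z(\Top(\cA|\cB))\simeq\Rep(\bar\cA\otimes\cB)$.
\end{enumerate}
\end{introthm}

\noindent
See Corollaries~\ref{cor:soliton} and~\ref{cor:inclusion}. For example, $\Rep(\Vir_{24})$ is the Drinfeld center of the category of topological lines of the moonshine net (Corollary~\ref{cor:holomorphic}).

\begin{introthm}[Bicommutant theorem]\label{C}
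The sectors of any boundary and the solitons of the bounded net are each other's commutants. In particular, the categories $\Sect(D)$, $\Rep(\cA)$, and $\Top(\cA|\cB)$ above, and the category of solitons of $\cA$, are their own bicommutants, and $\Sect(D)$ is a bicommutant category.
\end{introthm}

\noindent
This combines Theorem~\ref{thm:commutant} with the corollaries in Section~\ref{sec:applications}. For nets that are not strongly additive, the statement is one about dagger tensor categories; we do not discuss conjugations in that case.

\subsection*{The annular sector}

Our main tool is an analog of the annular sector of~\cite{BDH5}. There, Bartels, Douglas, and Henriques show that the Hilbert space of a bicolored annulus is the regular representation of a finite defect, in that it satisfies a Peter--Weyl theorem. They then use the annulus to extend local actions to longer intervals. Without finiteness, there is no sum over irreducible sectors to work with. What survives is the other characteristic property of a regular representation, namely that it absorbs everything else. Absorbing objects were brought to bear on commutants by Henriques~\cite{Hen2} and by Henriques and Penneys~\cite{HP}, and we follow them in this.

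Our observation is that the annular sector can be presented as an embedding $\theta$ of the boundary algebra \emph{into the net itself}. Absorption then becomes an equality $\sigma\theta=\theta$, valid for every sector $\sigma$ supported sufficiently near the boundary. That equality trivializes half-braidings directly, with no need for duals, conditional expectations, or a decomposition of $\theta$. The use of localized endomorphisms goes back to Doplicher, Haag, and Roberts~\cite{DHR}. For a result in a similar spirit about spin chains, under finiteness hypotheses, see~\cite{HJJY}.

\section{Boundaries and their sectors}

All Hilbert spaces are separable, and all homomorphisms are unital $*$-homomorphisms. A map \emph{fixes} an algebra if it is the identity on it, and \emph{preserves} the algebra if it maps it into itself. We omit the zero object from all our categories. We will use the following standard fact several times.
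\begin{enumerate}
\item[(F)] Two non-zero normal representations of a factor, both with infinite commutant, are unitarily equivalent.
\end{enumerate}

\subsection{Nets, boundaries, and three tensor categories}

We identify $S^1$ with $\R\cup\{\infty\}$. An interval is a closed proper arc with non-empty interior, and $I'$ is the closure of the complement of $I$. The notation $[s,t]$ always refers to an interval contained in $\R$.

\begin{definition}\label{def:net}
A \emph{net} $\cC$ is a family of infinite factors $\cC(I)\subset\mathbf B(H_0)$, indexed by the intervals of $S^1$, such that:
\begin{enumerate}
\item[(N1)] $\cC(I)\subset\cC(J)$ if $I\subset J$, and $\cC(I\cup J)=\cC(I)\vee\cC(J)$ if $I\cup J$ is an interval and the interiors of $I$ and $J$ meet;
\item[(N2)] $\cC(I)'=\cC(I')$;
\item[(N3)] for every diffeomorphism $\varphi$ supported in the interior of an interval $I$, there is a unitary $u\in\cC(I)$ with $u\,\cC(J)u^*=\cC(\varphi(J))$ for all $J$.
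\end{enumerate}
\end{definition}

\noindent
We say that such a $u$ \emph{implements $\varphi$ in $I$}. We write
\[
\fc:=\bigcup_{s<t}\cC([s,t])\qquad\text{and}\qquad \fc_t:=\bigcup_{s<t}\cC([s,t])\ \text{ with $t$ fixed}
\]
for the algebraic unions. Conformal nets are nets in this sense, as recalled in Section~\ref{sec:applications}.

\begin{definition}\label{def:boundary}
A \emph{boundary} of $\cC$ is a $*$-algebra $\fN\supset\fc$ that is the union of an increasing family of factors $N(t)$, $t\in\R$, with separable preduals. We require that $\cC([s,t])\subset N(t)$, that all these inclusions be normal, and that:
\begin{enumerate}
\item[(B1)] $N(s)$ commutes with $\cC([s,t])$;
\item[(B2)] $N(t)=N(s)\vee\cC([r,t])$ whenever $r<s<t$.
\end{enumerate}
\end{definition}

\noindent
One should picture the boundary as sitting at $-\infty$, and $N(t)$ as the algebra of everything to the left of $t$.

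\begin{definition}\label{def:categories}\
\begin{itemize}
\item[$\circ$] A \emph{sector supported below $r$} is an endomorphism of $\fN$ that restricts to a normal endomorphism of $N(t)$ for all $t\ge r$, and fixes $\cC([r,t])$ for all $t>r$. These form a category $\Sect_r$, and we set $\Sect(\fN):=\bigcup_r\Sect_r$.
\item[$\circ$] A \emph{soliton ending at $t$ and supported above $a$}, where $a<t$, is an endomorphism of $\fc_t$ that restricts to a normal endomorphism of $\cC([s,t])$ for all $s\le a$, and fixes $\cC([s,a])$ for all $s<a$. For $t=0$ these form a category $\Sol^a$, and we set $\Sol(\cC):=\bigcup_{a<0}\Sol^a$.
\item[$\circ$] A \emph{representation localized in $[a,b]$} is an endomorphism of $\fc$ that restricts to a normal endomorphism of $\cC([s,t])$ whenever $s\le a$ and $t\ge b$, and fixes $\cC([s,a])$ and $\cC([b,t])$ for all $s<a$ and $t>b$. As $[a,b]$ varies, these form a category $\Rep(\cC)$.
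\end{itemize}
A morphism $\sigma\to\sigma'$ is an element $x$ of $\fN$, $\fc_t$, or $\fc$, respectively, with $x\sigma(y)=\sigma'(y)x$ for all $y$. The tensor product is composition of endomorphisms, with $x\otimes x'=x\sigma(x')$ for $x:\sigma\to\sigma'$.
\end{definition}

The category $\Rep(\cC)$ is the usual one~\cite{DHR,GF}. Indeed, by (F), a representation of the net on a Hilbert space is equivalent to one that agrees with the vacuum on $\cC([a,b]')$, and by (N2) it is then localized in $[a,b]$. Conversely, a localized endomorphism $\rho$ acts on an arbitrary $\cC(J)$ as $\Ad z^*$, where $z$ is a unitary from $\rho$ to an endomorphism localized away from $J$. The braiding $\rho\rho'\to\rho'\rho$ is $z^*\rho(z)$, where $z$ is a unitary from $\rho'$ to an endomorphism localized to the left of $\rho$. The corresponding Hilbert space description of sectors is given in Appendix~\ref{app}.

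\subsection{Squeezing and stretching}

Fix a net $\cC$ and a boundary $\fN$ for the rest of this section and the next.

\begin{lemma}\label{lem:squeeze}\
\begin{enumerate}[\rm(i)]
\item If $u$ implements $\varphi$ in $[a,b]$, then $uN(t)u^*=N(\varphi(t))$ for all $t$.
\item If $x\in\fN$ commutes with $\cC([r,t])$ for all $t>r$, then $x\in N(r')$ for all $r'>r$.
\item If $a\le t$ and $x\in\fc_t$ commutes with $\cC([s,a])$ for all $s<a$, then $x\in\cC([a',t])$ for all $a'<a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (B1), $u$ commutes with $N(a)$, which settles the case $t\le a$. For $t>a$, write $N(t)=N(a)\vee\cC([a-1,t])$ and apply (N3).

(ii) Choose $t>r'$ with $x\in N(t)$, and let $u$ implement in $[r,t+1]$ a diffeomorphism sending $t$ to $r'$. Then $x=uxu^*\in N(r')$ by (i).

(iii) Choose $s<a'$ with $x\in\cC([s,t])$, and let $u$ implement in $[s-1,a]$ a diffeomorphism sending $s$ to $a'$. Then $x=uxu^*\in\cC([a',t])$.
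\end{proof}

\begin{corollary}\label{cor:transport}\
\begin{enumerate}[\rm(i)]
\item Every morphism of $\Sect_r$ lies in $N(r')$ for all $r'>r$. Every morphism between solitons ending at $t$ and supported above $a$ lies in $\cC([a',t])$ for all $a'<a$.
\item For any $r$, any $a<0$, and any interval $I\subset\R$, every sector is unitarily isomorphic to an object of $\Sect_r$, every object of $\Sol(\cC)$ to an object of $\Sol^a$, and every representation to one localized in $I$.
\end{enumerate}
\end{corollary}

\begin{proof}
A morphism commutes with every algebra that is fixed by both its source and its target, so (i) follows from Lemma~\ref{lem:squeeze}. For (ii), let $u$ implement, in an interval of $\R$, a diffeomorphism moving the support of $\sigma$ to the desired place. For solitons, take that interval of the form $[s,0]$. Then $\Ad u\circ\sigma\circ\Ad u^*$ has the desired support, and $u\sigma(u^*)$ is a unitary from $\sigma$ to it.
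\end{proof}

A sector is determined by its restriction to a single algebra $N(t_0)$, and we can recognize those restrictions:

\begin{lemma}\label{lem:stretch}
Let $r<t_0$, and let $\sigma_0$ be a normal endomorphism of $N(t_0)$ that fixes $\cC([r,t_0])$ and preserves $N(t)$ for $r\le t\le t_0$. Then $\sigma_0$ extends uniquely to a sector supported below $r$.
\end{lemma}

\begin{proof}
Pick $r'$ with $r<r'<t_0$. Given $t>t_0$, let $u$ implement in $[r',t+1]$ a diffeomorphism sending $t$ to $t_0$. Then $\sigma_t:=\Ad u^*\circ\sigma_0\circ\Ad u$ is a normal endomorphism of $N(t)$. It agrees with $\sigma_0$ on $N(r')$, because $u$ commutes with $N(r')$ and $\sigma_0$ preserves $N(r')$. It fixes $\cC([r,t])$, because $\Ad u$ carries that algebra onto $\cC([r,t_0])$. By (B2), these two properties characterize $\sigma_t$. Hence the $\sigma_t$ are compatible with one another and with $\sigma_0$, and they assemble into the unique extension.
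\end{proof}

\subsection{The annular sector of a boundary}

We now show that every boundary embeds into the net that it bounds.

\begin{proposition}\label{prop:annular}
For all $w<s$, there is a sector $\theta$ supported below $s$ such that
\[
\theta(N(t))\subset\cC([w,t])\qquad\text{for all }t\ge s.
\]
Consequently $\theta(\fN)\subset\fc$, and $\sigma\theta=\theta$ for every $\sigma\in\Sect_w$.
\end{proposition}

\begin{proof}
Pick $s<t_0<t_1$, and a normal representation $\pi$ of $N(t_1)$ of infinite multiplicity on a Hilbert space $K$. Both $t_1$ and $w$ lie in the interior of the arc $[s,t_0]'$, which runs from $t_0$ through $\infty$ to $s$. Let $u$ implement in that arc a diffeomorphism $\varphi$ with $\varphi(w)=t_1$. Then $u$ commutes with $\cC([s,t_0])$, and
\[
u\,\cC([w,t]')\,u^*=\cC([t,t_1])\qquad\text{for }s\le t\le t_0.
\]
In particular, $x\mapsto\pi(uxu^*)$ is a normal representation of $\cC([w,s]')$ on $K$, with infinite commutant. By (F), there is a unitary $V:K\to H_0$ such that
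\[
V\pi(uxu^*)V^*=x\qquad\text{for all }x\in\cC([w,s]').
\]

Define $\theta_0(y):=V\pi(y)V^*$ for $y\in N(t_0)$. This map fixes $\cC([s,t_0])$. For $s\le t\le t_0$, the algebra $N(t)$ commutes with $\cC([t,t_1])$, so $\theta_0(N(t))$ commutes with $\cC([w,t]')$. By (N2), we obtain
\[
\theta_0(N(t))\subset\cC([w,t])\subset N(t).
\]
Lemma~\ref{lem:stretch} therefore extends $\theta_0$ to a sector $\theta$ supported below $s$. For $t>t_0$, the required inclusion follows from $N(t)=N(t_0)\vee\cC([s,t])$. Finally, a sector $\sigma\in\Sect_w$ fixes every $\cC([w,t])$, hence it fixes the image of $\theta$.
\end{proof}

\noindent
We call any such $\theta$ an \emph{annular sector for $(w,s)$}.

\begin{remark}
In terms of Hilbert spaces, the sector $\theta$ is obtained by gluing a module of the boundary to the vacuum sector along an interval of $\cC$. For a folded defect, that interval is a white interval together with a black one, and the result is the annulus of~\cite{BDH5}. We will not need this interpretation.
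\end{remark}

\subsection{Solitons and representations act on the boundary}

The first use of the annular sector is to extend an action from the net to the larger algebra $N(t)$.

\begin{lemma}\label{lem:extend}
A soliton $\tau$ ending at $t$ and supported above $a$ extends uniquely to a normal endomorphism $\hat\tau$ of $N(t)$ that fixes $N(a)$.
\end{lemma}

\begin{proof}
Uniqueness follows from (B2). Pick $w<s<a$ and an annular sector $\theta$ for $(w,s)$. It is injective, as the $N(t)$ are factors, and
\[
\theta(N(t))=\theta(N(a))\vee\cC([s,t])\subset\cC([w,t]).
\]
The soliton $\tau$ fixes $\theta(N(a))\subset\cC([w,a])$ and preserves $\cC([s,t])$, so it preserves $\theta(N(t))$. Set $\hat\tau:=\theta^{-1}\tau\theta$. This map fixes $N(a)$ and agrees with $\tau$ on $\cC([s,t])$. For $s'<s$, it then agrees with $\tau$ on $\cC([s',t])=\cC([s',a])\vee\cC([s,t])$ as well.
\end{proof}

By uniqueness, $\hat\tau$ does not depend on $a$, and $\widehat{\tau\tau'}=\hat\tau\hat\tau'$. A representation $\rho$ localized in $[a,b]$ restricts to a soliton ending at $t$, for every $t\ge b$. The extensions of these solitons are compatible, and so they define a sector $\hat\rho\in\Sect_b$ that fixes $N(a)$.

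\begin{lemma}\label{lem:commute}
Let $r<a<t$, and let $\tau$ and $\tau'$ be solitons ending at $t$ and supported above $a$.
\begin{enumerate}[\rm(i)]
\item The endomorphism $\hat\tau$ commutes on $N(t)$ with every object of $\Sect_r$, and fixes every morphism of $\Sect_r$.
\item Every morphism $x:\tau\to\tau'$ intertwines $\hat\tau$ and $\hat\tau'$, and is fixed by every object of $\Sect_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $N(t)=N(a)\vee\cC([r,t])$. The first algebra is fixed by $\hat\tau$ and preserved by $\sigma\in\Sect_r$. The second is fixed by $\sigma$ and preserved by $\hat\tau$. Hence $\hat\tau\sigma=\sigma\hat\tau$. The morphisms of $\Sect_r$ lie in $N(a)$, by Corollary~\ref{cor:transport}.

(ii) By the same corollary, $x$ lies in $\cC([r,t])$, so it is fixed by $\Sect_r$. It also commutes with $N(r)$, which is fixed by both $\hat\tau$ and $\hat\tau'$. Since $N(r)$ and $\fc_t$ generate $N(t)$, it intertwines the two extensions.
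\end{proof}

The first part of this lemma has a converse, which is the second use of the annular sector.

\begin{proposition}\label{prop:descent}
Let $w<t$, and let $\rho$ be a normal endomorphism of $N(t)$ that commutes with every object of $\Sect_w$ and fixes every morphism of $\Sect_w$. Then for any $a<w$, the restriction $\tau:=\rho|_{\fc_t}$ is a soliton supported above $a$, and $\rho=\hat\tau$.
\end{proposition}

\begin{proof}
A unitary $y\in N(w)$ is a morphism $\id\to\Ad y$ in $\Sect_w$. Therefore $\rho$ fixes $N(w)$.

Let $s\le w$, and let $\theta\in\Sect_s\subset\Sect_w$ be an annular sector for $(s-1,s)$. For $x\in\cC([s,t])$, we have
\[
\rho(x)=\rho(\theta(x))=\theta(\rho(x))\in\cC([s-1,t]).
\]
Thus $\rho$ preserves $\fc_t$. Now let $s<s_1<w$. The algebra $\rho(\cC([s_1,t]))$ commutes with $\rho(\cC([s',s_1]))=\cC([s',s_1])$ for all $s'<s_1$. By Lemma~\ref{lem:squeeze}(iii), it is contained in $\cC([s,t])$. It follows that $\rho$ preserves $\cC([s,t])=\cC([s,w])\vee\cC([s_1,t])$, for every $s<w$. So $\tau$ is a soliton supported above $a$, and $\rho=\hat\tau$ by the uniqueness in Lemma~\ref{lem:extend}.
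\end{proof}

\section{The center and the commutant of the category of sectors}

\subsection{Straightening half-braidings}

Let $\cE$ be a tensor category of endomorphisms of a $*$-algebra $M$, with all intertwiners as morphisms, and closed under composition with inner automorphisms. Let $\cK$ be a strict dagger tensor category with a faithful strict dagger tensor functor to $\cE$, which we suppress from the notation.

An object of the commutant $\cK'$ is then an object $\rho\in\cE$ together with unitary intertwiners $e_\sigma:\rho\sigma\to\sigma\rho$, for $\sigma\in\cK$, such that
\begin{equation}\label{eq:half}
e_{\sigma\sigma'}=\sigma(e_{\sigma'})\,e_\sigma,\qquad\quad e_{\sigma'}\,\rho(x)=x\,e_\sigma\quad\text{for all }x:\sigma\to\sigma'\text{ in }\cK.
\end{equation}
A morphism $(\rho,e)\to(\rho',e')$ is an intertwiner $y:\rho\to\rho'$ with $\sigma(y)e_\sigma=e'_\sigma y$ for all $\sigma$. The tensor product of these two objects is $\rho\rho'$, with half-braiding $e_\sigma\rho(e'_\sigma)$.

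Let $\cK_0\subset\cK$ be a full tensor subcategory such that every object of $\cK$ is unitarily isomorphic to one of $\cK_0$. We call $\rho\in\cE$ \emph{straight for $\cK_0$} if it commutes with every object of $\cK_0$ and fixes every morphism of $\cK_0$.

\begin{lemma}\label{lem:straight}\
\begin{enumerate}[\rm(i)]
\item A straight endomorphism $\rho$ has a unique half-braiding with $e_\sigma=1$ for all $\sigma\in\cK_0$. It is given by $e_\sigma=z^*\rho(z)$, for any unitary $z:\sigma\to\sigma_0$ with $\sigma_0\in\cK_0$. These objects of $\cK'$ are closed under tensor product, and the morphisms between them are the intertwiners that are fixed by every object of $\cK_0$.
\item Suppose that there is an object $\theta\in\cK$ with $\sigma\theta=\theta$ for all $\sigma\in\cK_0$. Then every object of $\cK'$ is unitarily isomorphic to one of this form.
\end{enumerate}
\end{lemma}

\begin{proof}
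(i) The formula for $e_\sigma$ is forced by the second equation in~\eqref{eq:half}. Let $z:\sigma\to\sigma_0$ and $z':\sigma'\to\sigma_0'$ be unitaries as in the statement, and let $x:\sigma\to\sigma'$. Then $z'xz^*$ is a morphism of $\cK_0$, so it is fixed by $\rho$. That is, $z'^*\rho(z')\rho(x)=x\,z^*\rho(z)$. This proves that $e_\sigma$ is independent of $z$ and is natural. Using the unitary $z\sigma(z')=\sigma_0(z')z:\sigma\sigma'\to\sigma_0\sigma_0'$, we find
\[
e_{\sigma\sigma'}=\sigma(z'^*)\,z^*\,\sigma_0(\rho(z'))\,\rho(z)=\sigma(z'^*\rho(z'))\,z^*\rho(z)=\sigma(e_{\sigma'})\,e_\sigma.
\]
Closure under tensor product is immediate. The condition on a morphism $y$ reads $\sigma_0(y)=y$ for $\sigma_0\in\cK_0$. It implies the condition for all $\sigma$, since
\[
\sigma(y)z^*\rho(z)=z^*\sigma_0(y)\rho(z)=z^*y\rho(z)=z^*\rho'(z)y.
\]

(ii) Given $(\rho,e)$, put $v:=e_\theta$. Then $v$ is a unitary isomorphism from $(\rho,e)$ to the object $\rho_1:=\Ad v\circ\rho$ with half-braiding $e^1_\sigma:=\sigma(v)e_\sigma v^*$. For $\sigma\in\cK_0$, we have
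\[
v=e_\theta=e_{\sigma\theta}=\sigma(v)\,e_\sigma,
\]
and so $e^1_\sigma=1$. This says that $\rho_1$ commutes with $\sigma$. The second equation in~\eqref{eq:half} then says that $\rho_1$ fixes the morphisms of $\cK_0$.
\end{proof}

\subsection{Representations are the center of the sectors}

We first take $M=\fN$ and $\cK=\cE=\Sect(\fN)$. By Corollary~\ref{cor:transport}, any $\Sect_r$ may serve as $\cK_0$. If $\rho$ is localized in $[a,b]$, then by Lemma~\ref{lem:commute} the sector $\hat\rho$ is straight for $\Sect_r$ whenever $r<a$. It thereby acquires a half-braiding, which by uniqueness does not depend on $r$. Lemma~\ref{lem:commute}(ii) shows that morphisms of representations are morphisms in the center. We thus have a strict dagger tensor functor
\[
F:\Rep(\cC)\to Z(\Sect(\fN)),\qquad\rho\mapsto\hat\rho,\quad x\mapsto x.
\]

\begin{theorem}\label{thm:center}
For every boundary $\fN$ of a net $\cC$, the functor $F$ is an equivalence of braided dagger tensor categories.
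\end{theorem}

\begin{proof}
The braiding $F(\rho)F(\rho')\to F(\rho')F(\rho)$ in the center is the value of the half-braiding of $\hat\rho$ on $\hat\rho'$. To compute it, we may use a unitary $z\in\fc$ from $\rho'$ to a representation localized to the left of $\rho$. The result is $z^*\rho(z)$, so $F$ is braided.

The functor is clearly faithful. Let $y\in\fN$ be a morphism $F(\rho)\to F(\rho')$, and choose $r$ so that both objects are straight for $\Sect_r$. By Lemma~\ref{lem:straight}(i), the element $y$ is fixed by an annular sector $\theta$ for $(r-1,r)$. Hence $y=\theta(y)\in\fc$, and $y$ is a morphism $\rho\to\rho'$. So $F$ is full.

Finally, consider any object of $Z(\Sect(\fN))$, and fix $w\in\R$. An annular sector $\theta$ for $(w,w+1)$ satisfies $\sigma\theta=\theta$ for all $\sigma\in\Sect_w$. By Lemma~\ref{lem:straight}(ii), we may therefore assume that our object is a sector $\rho$ that is straight for $\Sect_w$, with the corresponding half-braiding. Choose $a<w<b$ with $\rho\in\Sect_b$. Applying Proposition~\ref{prop:descent} for every $t\ge b$, we find that $\rho|_{\fc}$ is a representation localized in $[a,b]$, whose extension is $\rho$. The given half-braiding and that of $F(\rho|_\fc)$ are both trivial on $\Sect_r$ for $r<a$, so they coincide.
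\end{proof}

\subsection{Sectors and solitons are each other's commutants}

We now take $M=N:=N(0)$, and let $\cE=\End(N)$ be the category of normal endomorphisms of $N$. As $N$ is an infinite factor, (F) identifies $\End(N)$ with the category of non-zero $N$-$N$-bimodules.

Let $\Sect_-:=\bigcup_{r<0}\Sect_r$; its inclusion into $\Sect(\fN)$ is an equivalence. We have two faithful strict dagger tensor functors
\[
\Sect_-\longrightarrow\End(N)\longleftarrow\Sol(\cC),
\]
given by restriction and by $\tau\mapsto\hat\tau$. We do not assume that they are full. By Lemma~\ref{lem:commute}, for $r<a<0$ the objects of $\Sol^a$ are straight for $\Sect_r$, and the objects of $\Sect_r$ are straight for $\Sol^a$. As before, Lemmas~\ref{lem:commute} and~\ref{lem:straight}(i) provide dagger tensor functors
\begin{equation}\label{eq:two}
\Sol(\cC)\to(\Sect_-)'\qquad\text{and}\qquad\Sect_-\to\Sol(\cC)'.
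\end{equation}

\begin{theorem}\label{thm:commutant}
Both functors in~\eqref{eq:two} are equivalences. Consequently $\Sect(\fN)$ and $\Sol(\cC)$ are their own bicommutants.
\end{theorem}

\begin{proof}
The first functor is treated like $F$. A morphism $y\in N$ between the images of two solitons is fixed by some annular sector in $\Sect_-$. It therefore lies in $\fc_0$, and is a morphism of solitons. For essential surjectivity, pick $w<s<0$ and apply Lemma~\ref{lem:straight}(ii) with an annular sector for $(w,s)$. Every object of $(\Sect_-)'$ is then isomorphic to one that is straight for $\Sect_w$. By Proposition~\ref{prop:descent}, such an object is of the form $\hat\tau$. Its half-braiding agrees with that of $\hat\tau$, as both are trivial on $\Sect_r$ for $r$ sufficiently negative.

For the second functor, we need absorbing solitons. Given $a<t<0$, let $u$ implement in $[a,1]$ a diffeomorphism sending $0$ to $t$, and put $\kappa_{a,t}:=\Ad u|_{\fc_0}$. This is an object of $\Sol^a$ with image $\fc_t$. Its extension is $\Ad u|_N$. We thus have
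\[
\hat\kappa_{a,t}(N)=N(t)\qquad\text{and}\qquad\tau\kappa_{a,t}=\kappa_{a,t}\quad\text{for all }\tau\in\Sol^t.
\]

Let $\sigma,\sigma'\in\Sect_r$ with $r<0$, and let $y\in N$ be a morphism between their images in $\Sol(\cC)'$. Pick $r<a<t<0$. Then $y=\hat\kappa_{a,t}(y)\in N(t)$. So for every $t'>0$, the element $y$ commutes with $\cC([t,t'])$, which is fixed by $\sigma$ and $\sigma'$. It also intertwines $\sigma$ and $\sigma'$ on $N$. By (B2), it intertwines them on $N(t')$. Hence $y$ is a morphism of sectors, and the functor is full.

Now consider an object of $\Sol(\cC)'$, and fix $a<0$. By Lemma~\ref{lem:straight}(ii), applied with $\kappa_{a-1,a}$ in the role of $\theta$, we may assume that it is an endomorphism $\sigma$ that is straight for $\Sol^a$. A unitary $y\in\cC([a,0])$ is a morphism $\id\to\Ad y$ in $\Sol^a$, so $\sigma$ fixes $\cC([a,0])$. For $a<t<0$, we have
\[
\sigma(N(t))=\sigma\hat\kappa_{a,t}(N)=\hat\kappa_{a,t}\sigma(N)\subset N(t).
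\]
By Lemma~\ref{lem:stretch}, $\sigma$ extends to a sector supported below $r$, for any $r$ with $a<r<0$. The given half-braiding and that of this sector are both trivial on $\Sol^{a'}$ for $r<a'<0$, so they coincide.

Finally, the canonical functor $\Sect_-\to(\Sect_-)''$ equips $\sigma\in\Sect_r$ with the inverses of the half-braidings of the objects of $(\Sect_-)'$. These are trivial on the solitons in $\Sol^a$ when $a>r$. Under the first equivalence in~\eqref{eq:two}, the canonical functor is therefore identified with the second one. The same argument applies with the roles of sectors and solitons exchanged.
\end{proof}

\section{Defects, solitons, and conformal inclusions}\label{sec:applications}

We recall the properties of conformal nets that we need. A non-trivial chiral net has local algebras of type $\mathrm{III}_1$, satisfies Haag duality~\cite{BGL,GF}, and is additive and continuous from the inside~\cite{FJ}. Axiom (N3) follows from diffeomorphism covariance and Haag duality. A chiral net is also \emph{split}: if $I$ lies in the interior of $J$, there is a type I factor between $\cA(I)$ and $\cA(J)$~\cite{MTW}.

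For a coordinate-free net, strong additivity, inner covariance, and splitness are axioms, and Haag duality is proven in~\cite{BDH1}. If the net is non-trivial, its local algebras are infinite. Indeed, a type I factor lying between two of them contains infinitely many commuting non-trivial factors, and so is of type $\mathrm I_\infty$.

Non-trivial conformal nets of either kind are thus nets in the sense of Definition~\ref{def:net}. So are their tensor products and their mirror images $\bar\cA(I):=\cA(-I)$. By covariance, the exponential map induces isomorphisms
\begin{equation}\label{eq:fold}
\bar\cA([s,t])\cong\cA([-e^t,-e^s])\qquad\text{and}\qquad\cB([s,t])\cong\cB([e^s,e^t]),
\end{equation}
compatible with inclusions of intervals.

\subsection{Defects}

Let $D$ be an irreducible $\cA$-$\cB$-defect in the sense of~\cite[Def.~1.7]{BDH3}, so that its values on genuinely bicolored intervals are factors. Color the negative half-line white and the positive half-line black, and set
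\[
N(t):=D([-e^t,e^t]).
\]
The two algebras in~\eqref{eq:fold} are commuting subalgebras of $N(t)$. By splitness, the first is contained in a type I factor that commutes with the second. They therefore generate a copy of the spatial tensor product $(\bar\cA\otimes\cB)([s,t])$. Conditions (B1) and (B2) follow from the locality and strong additivity axioms for $D$. So $\fN_D:=\bigcup_t N(t)$ is a boundary of $\bar\cA\otimes\cB$.

\begin{corollary}\label{cor:defect}
If $\cA$ and $\cB$ are not both trivial, then $Z(\Sect(D))\simeq\Rep(\bar\cA\otimes\cB)$, and $\Sect(D)$ is a bicommutant category with commutant $\Sol(\bar\cA\otimes\cB)$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:BDH}, the category $\Sect(\fN_D)$ is equivalent to $\Sect(D)$, compatibly with the functors to $N(0)$-bimodules. Theorems~\ref{thm:center} and~\ref{thm:commutant} therefore apply. The category $\Sect(D)$ is a full subcategory of bimodules, by strong additivity, and it is closed under conjugation~\cite[Sec.~2.1]{BDH5}. It therefore carries a compatible conjugation.
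\end{proof}

\subsection{Solitons}

Let $\cA$ be a non-trivial conformal net. Let $N(t)$ be the algebra of the arc that runs from $\infty$ to $t$ through the real numbers less than $t$. This defines a boundary of $\cA$ that acts on the vacuum Hilbert space, and $N(t)'$ is the algebra of the complementary arc. By Lemma~\ref{lem:strip}, its sectors are the Hilbert spaces with compatible actions of $\cA(I)$ for all intervals $I$ whose interior does not contain $\infty$. These are the solitons based at $\infty$, as in~\cite{Hen2}. Theorems~\ref{thm:center} and~\ref{thm:commutant} give the following.

\begin{corollary}\label{cor:soliton}
The category of solitons of any non-trivial conformal net $\cA$ is its own bicommutant, and its Drinfeld center is $\Rep(\cA)$.
\end{corollary}

\subsection{Conformal inclusions}\label{sec:inclusions}

Let $\cA$ be a non-trivial chiral net, and let $\cB\subset\cA$ be a subnet containing the Virasoro subnet. Let $\Top(\cA|\cB)$ be the category of endomorphisms of $\bigcup_y\cA([-y,y])$ such that, for some $x>0$, the endomorphism
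\begin{itemize}
\item[$\circ$] restricts to a normal endomorphism of $\cA([-y,y])$ for all $y\ge x$, and
\item[$\circ$] fixes $\cA([-y,-x])$ and $\cB([x,y])$ for all $y>x$.
\end{itemize}
Such an endomorphism describes a line running off to the right that is invisible to $\cB$. For inclusions of finite index, compare~\cite{Bis}. By additivity, $\Top(\cA|\cA)=\Rep(\cA)$.

\begin{corollary}\label{cor:inclusion}
The category $\Top(\cA|\cB)$ is its own bicommutant, and its Drinfeld center is $\Rep(\bar\cA\otimes\cB)$. In particular, $\Rep(\cA)$ is its own bicommutant and $Z(\Rep(\cA))\simeq\Rep(\bar\cA\otimes\cA)$.
\end{corollary}

\begin{proof}
Set $N(t):=\cA([-e^t,e^t])$. As for defects, splitness and~\eqref{eq:fold} embed $(\bar\cA\otimes\cB)([s,t])$ into $N(t)$, and (B1) holds by locality.

To check (B2), let $r<s<t$, and let $P$ be the algebra generated by $N(s)$, $\cA([-e^t,-e^r])$, and $\cB([e^r,e^t])$. By additivity, $P$ contains $\cA([-e^t,e^s])$. As $\cB$ contains the Virasoro subnet, $P$ also contains unitaries implementing on $\cA$ all diffeomorphisms supported in the interior of $[e^r,e^t]$. So $P$ contains $\cA([-e^t,x])$ for every $x$ with $0<x<e^t$. By continuity from the inside, $P=N(t)$.

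We thus have a boundary of $\bar\cA\otimes\cB$, and its category of sectors is $\Top(\cA|\cB)$ by definition. Now apply Theorems~\ref{thm:center} and~\ref{thm:commutant}.
\end{proof}

For $\cB=\cA$, the functor $F$ places the two tensor factors on the negative and positive half-lines, and makes them commute with the representations localized in between. On product representations it is therefore the usual factorization functor, which equips one factor with the braiding and the other with the reverse braiding.

Recall that a chiral net is \emph{holomorphic} if it has finite index and no irreducible representation other than the vacuum. Examples are the $E_8$ lattice net and the moonshine net~\cite{KL}, with central charges $8$ and $24$.

\begin{corollary}\label{cor:holomorphic}
If $\cA$ is holomorphic, then $Z(\Top(\cA|\cB))\simeq\Rep(\cB)$. In particular, $\Rep(\Vir_c)\simeq Z(\Top(\cA|\Vir_c))$, where $c$ is the central charge of $\cA$.
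\end{corollary}

\begin{proof}
It suffices to show that the braided functor $\rho\mapsto\id\otimes\rho$ from $\Rep(\cB)$ to $\Rep(\bar\cA\otimes\cB)$ is an equivalence. It is fully faithful because the vacuum representation $H_0$ of $\bar\cA$ is irreducible. Every representation of a net of finite index is a direct sum of irreducible ones~\cite{KLM}. Hence a representation of $\bar\cA\otimes\cB$ is, as a representation of $\bar\cA$, of the form $H_0\otimes K$. Each $\cB(J)$ commutes with $\bar\cA(I)$ for all sufficiently short intervals $I$, since $I$ and $J$ then lie in a common interval. Those algebras $\bar\cA(I)$ generate $\mathbf B(H_0)$. So $\cB$ acts on $K$, and the functor is essentially surjective.
\end{proof}

\appendix

\section{Sectors as Hilbert spaces}\label{app}

Suppose that a boundary $\fN$ acts on a Hilbert space $H$, normally on each $N(t)$, and let $N(t)'$ be the commutant in $\mathbf B(H)$. Both $N(t)$ and $N(t)'$ are infinite factors, since they contain local algebras of $\cC$. A \emph{strip representation} is a non-zero Hilbert space with normal actions $\pi_t$ of $N(t)$ and $\pi'_t$ of $N(t)'$, for all $t$. We require that these be compatible with inclusions, that $\pi_t$ commute with $\pi'_t$, and that $\pi_t=\pi'_s$ on $\cC([s,t])$.

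\begin{lemma}\label{lem:strip}
The category $\Sect(\fN)$ is equivalent to the category of strip representations. The equivalence sends $\sigma\in\Sect_r$ to the Hilbert space $H$, with $\pi_t=\sigma|_{N(t)}$ for all $t$, and with $\pi'_t=\id$ for $t>r$.
\end{lemma}

\begin{proof}
Given a sector $\sigma$ and $t\in\R$, choose a unitary $z$ from $\sigma$ to a sector supported below some number less than $t$, and set $\pi'_t:=\Ad z^*$. Two choices of $z$ differ by an element of $N(t)$, by Corollary~\ref{cor:transport}(i). So $\pi'_t$ is well defined, and the axioms of a strip representation follow at once.

Let $\tilde\sigma$ be another sector, with corresponding unitary $\tilde z$. An operator $x$ intertwines the two actions of $N(t)'$ if and only if $\tilde zxz^*\in N(t)$. This condition forces $x\in\fN$, and by Corollary~\ref{cor:transport}(i) it holds for all morphisms of sectors. So the functor is well defined on morphisms and fully faithful.

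Given a strip representation, use (F) to identify its Hilbert space with $H$ in such a way that $\pi'_0=\id$. For $t\ge0$, the algebra $\pi_t(N(t))$ then commutes with $N(t)'$, and so the $\pi_t$ define a sector $\sigma$ supported below $0$. For $t<0$, use (F) again to find a unitary $z$ with $\Ad z\circ\pi'_{t-1}=\id$. It commutes with $N(0)'$, so $z\in N(0)$, and by the same reasoning $\Ad z\circ\sigma$ is supported below $t-1$. As $\pi'_t=\Ad z^*$, the given strip representation is the one associated to $\sigma$.
\end{proof}

\begin{corollary}\label{cor:BDH}
For an irreducible defect $D$ as in Corollary~\ref{cor:defect}, the category $\Sect(\fN_D)$ is equivalent to the tensor category of non-zero $D$-$D$-sectors of~\cite{BDH3}, compatibly with the functors to $N(0)$-bimodules.
\end{corollary}

\begin{proof}
Take $H$ to be the vacuum sector $L^2(N(0))$ of $D$, on the bicolored circle with color changes at $0$ and $\infty$. Put $I_t:=[-e^t,e^t]$. The commutant of $N(0)$ is $D(I_0')$. The argument of Lemma~\ref{lem:squeeze}(i) applies equally to the algebras $D(I_t')$. Conjugating by a unitary that implements a diffeomorphism sending $0$ to $t$, we therefore obtain $N(t)'=D(I_t')$ for all $t$.

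Every interval on which a $D$-$D$-sector carries an action is contained in some $I_t$ or in some $I_t'$. Hence $D$-$D$-sectors are exactly the strip representations. By Lemma~\ref{lem:strip}, an object $\sigma\in\Sect_-$ corresponds to the bimodule $L^2(N(0))$ with its left action twisted by $\sigma$. By strong additivity, a sector is determined by its underlying bimodule, and sectors have the same morphisms as bimodules. The tensor product of sectors is Connes fusion over $N(0)$, which corresponds to composition of endomorphisms. (We order the two factors so that this is the case; the opposite convention reverses the braiding on the center.)
\end{proof}

\end{document}
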